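\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\cO{{\mathscr O}}
\def\NS{{\mathrm{NS}}}
\def\Tr{{\mathrm{Tr}}}
\def\dlog{d\log}
\def\ol#1{\overline{#1}}
\def\tpi{2\pi\sqrt{-1}}

\begin{document}
\title[Explicit curves on Fermat surfaces]{Explicit curves on Fermat surfaces and the log formula for ${}_3F_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula which recovers the equations of a curve on a smooth surface in $\bP^3$ from the periods of its Hodge class. For cyclic covers of the plane the formula is finite and algebraic. For Fermat surfaces it yields generators of the rational N\'eron--Severi group in every degree, including the exceptional classes left open by Aoki and Shioda. The generators come from Pad\'e approximants to the exponential of a sum of Appell series. Assuming a weak form of the period conjecture, we also prove the converse of the log formula of Asakura, Otsubo and Terasoma.
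\end{abstract}
\maketitle

\section{Introduction}\label{intro-sect}
Write $(a)_n=\Gamma(a+n)/\Gamma(a)$. Unlike the Gauss series at $1$, the sum
\[
{}_3F_2\left({a_1,a_2,a_3\atop b_1,b_2};1\right)=\sum_{n\geq0}\frac{(a_1)_n(a_2)_n(a_3)_n}{(b_1)_n(b_2)_n\,n!}
\]
is known in closed form only for special parameters. Asakura, Otsubo and Terasoma found a class of such parameters by a geometric argument. We denote the fractional part of $x$ by $\{x\}$.

\begin{thm}[Log formula, \cite{AOT}]\label{log-thm}
Let $a,b,q\in\Q$ with $a,b,q,q-a,q-b,q-a-b\notin\Z$. If
\begin{equation}\label{cond}
\{hq\}+\{h(a-q)\}+\{h(b-q)\}+\{h(q-a-b)\}=2
\end{equation}
for every integer $h$ prime to the denominators of $a,b,q$, then the number
\begin{equation}\label{value}
B(a,b)\,{}_3F_2\left({a,b,q\atop a+b,q+1};1\right)
\end{equation}
is a $\ol\Q$-linear combination of $1$ and logarithms of algebraic numbers.
\end{thm}

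Condition \eqref{cond} says that part of the cohomology of a Fermat surface
\[
X_m:\ x^m+y^m+z^m+w^m=0
\]
consists of Hodge classes. The logarithms come from curves representing these classes, which exist by the Lefschetz $(1,1)$ theorem. Asakura and Yabu \cite{AY} showed how to make the log formula explicit once generators of a N\'eron--Severi group are known, and they identified the search for generators as the remaining difficulty.

For Fermat surfaces this is an old problem. Let $\mathfrak B_m$ be the set of $\alpha\in\{1,\dots,m-1\}^4$ such that $\sum_\nu\{h\alpha_\nu/m\}=2$ for all $h\in(\Z/m)^\times$. It indexes the primitive Hodge classes of $X_m$. By Shioda and Aoki \cite{Sh,Ao}, these sets consist of four infinite families and $101$ exceptional Galois orbits (see the list in \cite{Te}). Lines and the curves found by Aoki and Shioda in 1983 \cite{AS} represent the infinite families. The exceptional classes were left open, and they are also the cases omitted from Terasoma's explicit log formulas \cite{Te}.

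\medskip

The aim of this paper is to construct curves for all these classes by one formula. It involves the Appell series
\[
\mathscr F(a,b;c;s,t)=F_3(a,b,1,1;c;s,t)=\sum_{p,p'\geq0}\frac{(a)_p(b)_{p'}}{(c)_{p+p'}}s^pt^{p'}.
\]
For $\alpha\in\mathfrak B_m$, let $[\alpha]\subset\mathfrak B_m$ be its orbit under $(\Z/m)^\times$, and put
\begin{equation}\label{eta-alpha}
\eta_\alpha=\sum_{\beta\in[\alpha]}c_\beta\,
\frac{x^{\beta_1}y^{\beta_2}z^{\beta_3}w^{\beta_4}}{(xy)^m}\,
\mathscr F\left(1-\frac{\beta_1}m,1-\frac{\beta_2}m;1+\frac{\beta_4}m;-\frac{w^m}{x^m},-\frac{w^m}{y^m}\right),
\end{equation}
\[
c_\beta=\frac{-4\pi^2}{\Gamma(\beta_1/m)\,\Gamma(\beta_2/m)\,\Gamma(\beta_3/m)\,\Gamma(1+\beta_4/m)}.
\]
The numbers $c_\beta$ are algebraic \cite{KO}.

\begin{thm}\label{fermat-thm}
Let $m\geq2$, $\alpha\in\mathfrak B_m$ and $r=4m^3+m$. Write the elements of
\[
\ol\Q[x^{\pm1},y^{\pm1},z,w]/(x^m+y^m+z^m+w^m,\ w^{2r+1})
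\]
with degree $<m$ in $z$. Let $V^\pm$ be the space of homogeneous elements $A$ of degree $r$ such that $A$ contains no negative power of $y$ and $\exp(\pm\eta_\alpha)A$ contains no negative power of $x$.
\begin{enumerate}
\item $V^+$ and $V^-$ are nonzero, and each is the kernel of an explicit finite matrix. The product of an element of $V^+$ and an element of $V^-$ is a polynomial.
\item For any nonzero $A\in V^+$, the equations $AA'=0$ $(A'\in V^-)$ define a curve $D_\alpha$ on $X_m$.
\item A plane section and the translates of the curves $D_\alpha$ $(\alpha\in\mathfrak B_m)$ under the diagonal group $\mu_m^3$ generate $\NS(X_m)\otimes\Q$.
\end{enumerate}
\end{thm}

Generators for the hypergeometric fibrations of Gauss type in \cite{AY} follow (Example \ref{gauss-ex}). We make no attempt to minimize the degree $r$.

Theorem \ref{fermat-thm} is a case of our main result, Theorem \ref{main-thm}, which applies to every primitive integral Hodge class on every smooth surface in $\bP^3$. We represent the class by a $2$-cycle in the affine part and form the generating series of its moments. The exponential of this series turns out to be a transition function of the corresponding line bundle near the curve at infinity. The equations of a curve then come from a linear system. This system is infinite in general. On a cyclic cover of the plane, it is finite for a suitable multiple of each class.

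Our second result concerns the necessity of \eqref{cond}. It is conditional on a consequence of Grothendieck's period conjecture, stated as Hypothesis (P) in \S\ref{conv-sect}.

\begin{thm}\label{conv-thm}
Assume {\rm(P)}. Let $a,b,q\in\Q$ with $a,b,q,q-a,q-b,q-a-b\notin\Z$. If \eqref{cond} fails for some $h$ prime to the denominators, then \eqref{value} is transcendental over the field generated by $\ol\Q$ and all logarithms of algebraic numbers. Thus the log formula holds if and only if the condition of Theorem \ref{log-thm} does.
\end{thm}

Statements of the type (P) were recently announced by OpenAI \cite{OA}; see the accounts in \cite{Wa,Xi}. We have not verified them and keep (P) as a hypothesis. It is used only in \S\ref{conv-sect}.

\medskip

In \S\ref{period-sect} we fix notation and recall the periods of Fermat surfaces. The general formula is proved in \S\ref{main-sect}. In \S\ref{ex-sect} we deduce Theorem \ref{fermat-thm} and give examples. Theorem \ref{conv-thm} is proved in \S\ref{conv-sect}.

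\medskip

We end with the closest earlier work. Movasati and Sert\"oz \cite{MS} studied the reconstruction of curves from periods through an ideal defined by conditions linear in the periods. Their ideal recovers curves in favorable cases; see \cite{CPS} for its scope and limits. A correspondence between curves can be computed from its action on differentials by the algorithm of \cite{CMSV}. What we add is a closed formula in the periods.

Our tools are classical. The exponential sequence is used as in Kodaira--Spencer \cite{KS}. The description of sections by the exponential of a polar part is that of Baker--Akhiezer functions \cite{Kr}. Line bundles on thickened curves have been studied by residue duality in, for example, \cite{We,NN}.

\section{Periods and Hodge Cycles}\label{period-sect}
\subsection{Moments of a 2-cycle}\label{moment-sect}
Give $x,y,z,w$ the weights $1,1,1,e$. Let $F$ be a homogeneous polynomial of degree $d=ne\geq2$, in which $z^d$ has coefficient $1$ and $w^n$ has a nonzero coefficient. Put
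\[
S=\C[x,y,z,w]/(F),\quad X=\mathrm{Proj}\,S,\quad C=\{w=0\},\quad U=X\setminus C,
\]
and assume that $X$ is smooth. In suitable coordinates, every smooth surface of degree $\geq2$ in $\bP^3$ has this form with $e=1$ and $C$ smooth. So does every cyclic cover of the plane with smooth branch curve, with $F=f(x,y,z)+w^n$ and $e=(\deg f)/n$.

The map $(x:y:z):X\to\bP^2$ is finite of degree $n$. Hence $\cO(1)$ is ample and globally generated, and its class $H$ satisfies $H^2=n$. Since $S$ is free over $\C[x,y,z]$, we have $H^0(X,\cO(r))=S_r$ and $H^1(X,\cO)=0$. The Poincar\'e residue
\[
\Omega=\frac{xyw}{F_z}\,\dlog\frac yx\wedge\dlog\frac w{x^e},\qquad F_z=\frac{\partial F}{\partial z},
\]
is a nowhere vanishing section of $\Omega^2_X(3+e-d)$. In particular $K_X=(d-3-e)H$.

Throughout, $(i,j,k)$ denotes a triple of integers such that
\[
i,j\geq1,\qquad 1\leq k\leq d,\qquad l:=(i+j+k-d)/e\in\Z.
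\]
Put $\omega_{ijk}=x^{i-1}y^{j-1}z^{k-1}w^{-l-1}\Omega$. The ring $S$ is free over $\C[x,y,w]$ with basis $1,z,\dots,z^{d-1}$. Therefore, for every $N\geq0$,
\begin{equation}\label{basis}
\{\omega_{ijk}:\ l<N\}\ \text{ is a basis of }\ H^0(X,\Omega^2_X(NC)).
\end{equation}
The {\it moments} of $\gamma\in H_2(U,\Z)$ are the numbers
\[
\mu_{ijk}(\gamma)=\frac1{\tpi}\int_\gamma\omega_{ijk}.
\]
We also write $\gamma$ for the Poincar\'e dual class in $H^2(X,\Z)$. It satisfies $\gamma\cdot H=0$. We call $\gamma$ a {\it Hodge cycle} if its moments with $l<0$ vanish, that is, if this class is of type $(1,1)$. We call it {\it strict} if its moments with $l=0$ vanish as well.

\begin{lem}\label{strict-lem}
If $C$ is irreducible, every integral Hodge class orthogonal to $H$ is the class of a Hodge cycle. If $F=f(x,y,z)+w^n$, then $n$ times such a class is, in $H^2(X,\Q)$, the class of a strict Hodge cycle.
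\end{lem}
\begin{proof}
The first assertion follows from $H_2(U,\Z)\cong H^2_c(U,\Z)$ and the exact sequence $H^2_c(U)\to H^2(X)\to H^2(C)=\Z$.

For the second, let $\tau$ generate the covering group and put $\gamma'=n\gamma-\sum_{\nu=0}^{n-1}\tau^\nu\gamma$. Each $\omega_{ijk}$ is an eigenform of $\tau$, and it is invariant when $l=0$. So $\gamma'$ is a strict Hodge cycle. The class $\sum_\nu\tau^\nu\gamma$ comes from $H^2(\bP^2,\Q)$ and is orthogonal to $H$, so it is zero.
\end{proof}

\subsection{Fermat surfaces}\label{fermat-sect}
Let $X=X_m$, so that $e=1$ and $d=n=m$. Put $\epsilon=\exp(\pi\sqrt{-1}/m)$ and $\zeta=\epsilon^2$. The group $G=\mu_m^3$ is generated by $u_1,u_2,u_3$, which multiply $x,y,z$ respectively by $\zeta$. Pham's cycle is
\[
\delta=(1-u_1)(1-u_2)(1-u_3)\Delta,\qquad \Delta=\{(x:y:z:\epsilon)\in X_m:\ x,y,z\geq0\}.
\]
We use two known facts.
\begin{enumerate}
\item[\bf(a)] (\cite{Ph}, \cite{Lo}) The $\Z[G]$-module $H_2(U,\Z)$ is generated by $\delta$, and
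\[
\sum_{g\in G}(\delta\cdot g\delta)\,g=-(1-u_1)(1-u_2)(1-u_3)\big(1-(u_1u_2u_3)^{-1}\big).
\]
In particular $\sum_g|\delta\cdot g\delta|\leq16$.
\item[\bf(b)] (\cite{Sh}) $\NS(X_m)\otimes\C$ is the sum of $\C H$ and the eigenspaces of $H^2(X_m,\C)$ for the characters $\chi_\beta:u_\nu\mapsto\zeta^{\beta_\nu}$ with $\beta\in\mathfrak B_m$.
\end{enumerate}
Dirichlet's integral gives
\[
\int_\Delta\omega_{ijk}=\frac{\epsilon^{-l}}{m^3}\,\frac{\Gamma(i/m)\Gamma(j/m)\Gamma(k/m)}{\Gamma(1+l/m)}.
\]
Passing from $\Delta$ to $\delta$ multiplies this by $(1-\zeta^i)(1-\zeta^j)(1-\zeta^k)$. The reflection formula reads $(1-\zeta^i)\Gamma(i/m)=-\tpi\,\epsilon^i/\Gamma(1-i/m)$, and $\epsilon^{i+j+k}=-\epsilon^l$. Hence
\begin{equation}\label{pham}
\int_\delta\omega_{ijk}=\frac{(\tpi/m)^3}{\Gamma(1-i/m)\,\Gamma(1-j/m)\,\Gamma(1-k/m)\,\Gamma(1+l/m)}.
\end{equation}

\section{Explicit Lefschetz Theorem}\label{main-sect}
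We return to the surface $X$ of \S\ref{moment-sect} and fix a Hodge cycle $\gamma$. We first describe the associated line bundle on a thickening of $C$, and then show that its sections extend to $X$. We work in the analytic topology and use GAGA freely.

\subsection{Laurent series along the curve at infinity}\label{laurent-sect}
For $N\geq1$, let $C_N\subset X$ be the subscheme $w^N=0$. Let $R_r$ be the space of series
\[
\sum c_{ab\kappa\lambda}\,x^ay^bz^\kappa w^\lambda\qquad(a,b\in\Z,\quad 0\leq\kappa<d,\quad 0\leq\lambda<N)
\]
which are homogeneous of degree $r$ and converge whenever $xy\neq0$. The relations $F=w^N=0$ make $R=\bigoplus_rR_r$ a graded ring. Let $R'$ be the subring of series with no negative power of $y$, and $R''$ that of series with no negative power of $x$. Then
\begin{equation}\label{cap}
R'\cap R''=S/(w^N).
\end{equation}
The map $(x:y):C_N\to\bP^1$ is finite, and the direct image of $\cO(r)$ is the sum of the sheaves $\cO(r-\kappa-e\lambda)z^\kappa w^\lambda$. So $R'_r$, $R''_r$ and $R_r$ are the spaces of holomorphic sections of $\cO(r)$ on the parts of $C_N$ where $x\neq0$, $y\neq0$ and $xy\neq0$ respectively.

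Let $\Phi_k$ be the polynomial part of $F/z^k$ with respect to $z$. We define the {\it moment series} of $\gamma$ as the finite sum
\begin{equation}\label{eta}
\eta_\gamma=\sum_{\substack{(i,j,k)\\0\leq l<N}}\mu_{ijk}(\gamma)\,\frac{\Phi_k\,w^l}{x^iy^j}\ \in R_0.
\end{equation}
It is a \v Cech cocycle for the covering of $C_N$ by $\{x\neq0\}$ and $\{y\neq0\}$. Let $[\eta_\gamma]\in H^1(C_N,\cO)$ be its class.

\subsection{The logarithm of a line bundle}
The sequence $0\to\cO(-NC)\to\cO\to\cO_{C_N}\to0$ gives a connecting map
\[
\partial:H^1(C_N,\cO)\longrightarrow H^2(X,\cO(-NC)),
\]
which is injective since $H^1(X,\cO)=0$. Let $\langle\ ,\ \rangle$ be the Serre pairing of its target with $H^0(X,\Omega_X^2(NC))$, normalized as the integral of a Dolbeault representative.

\begin{lem}\label{res-lem}
For all $\psi\in H^0(X,\Omega^2_X(NC))$, and with a sign independent of $\psi$,
\[
\langle\partial[\eta_\gamma],\psi\rangle=\pm\tpi\int_\gamma\psi.
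\]
\end{lem}
\begin{proof}
The sets $\{x\neq0\}$, $\{y\neq0\}$, $\{w\neq0\}$ cover $X$, and the last does not meet $C$. The expression \eqref{eta} defines a regular function on $\{xy\neq0\}\subset X$. So $\partial[\eta_\gamma]$ is represented by the function $\pm\eta_\gamma$ on the triple intersection.

Choose a subordinate partition of unity $\rho_x,\rho_y,\rho_w$ depending only on the point $(|x|:|y|:|w|^{1/e})$ of the $2$-simplex. The \v Cech--Dolbeault formula gives
\[
\langle\partial[\eta_\gamma],\psi\rangle=\pm2\int_X\eta_\gamma\psi\wedge d\rho_y\wedge d\rho_w.
\]
The integrand has compact support in $\{xyw\neq0\}$. This open set is finite over the torus with coordinates $s=y/x$ and $t=w/x^e$. The trace of $\eta_\gamma\psi$ to the torus is $\varphi\,\dlog s\wedge\dlog t$ for a Laurent polynomial $\varphi$.

Integration over the arguments of $s$ and $t$ gives $(\tpi)^2$ times the constant term $\varphi_0$ of $\varphi$. The remaining integral of $2\,d\rho_y\wedge d\rho_w$ is $\pm1$, because $(\rho_x,\rho_y,\rho_w)$ maps the simplex to itself and preserves its faces. So the pairing equals $\pm(\tpi)^2\varphi_0$.

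We have $F(x,y,T,w)=(T-z)\sum_k\Phi_kT^{k-1}$ in $S[T]$. Euler's lemma on dual bases therefore gives
\[
\Tr\left(z^{k-1}\Phi_{k'}/F_z\right)=\begin{cases}1&k=k',\\0&k\neq k',\end{cases}\qquad(1\leq k,k'\leq d),
\]
where the trace is taken to $\C(x,y,w)$. For $\psi=\omega_{ijk}$ we obtain
\[
\varphi=\sum_{i',j'}\mu_{i'j'k}(\gamma)\,x^{i-i'}y^{j-j'}w^{l'-l},
\]
the sum being over the triples $(i',j',k)$ with $0\leq l'<N$. Hence $\varphi_0=\mu_{ijk}(\gamma)$; for $l<0$ both sides are zero. The lemma now follows from \eqref{basis}.
\end{proof}

\begin{prop}\label{log-prop}
There is a line bundle $L$ on $X$ with $c_1(L)=\pm\gamma$ whose restriction to $C_N$ has the transition function $\exp(\eta_\gamma)$. Thus for every $r$ there are identifications
\begin{equation}\label{V}
H^0(C_N,L^{\pm1}(r))=V_r^\pm:=\{A\in R'_r:\ \exp(\pm\eta_\gamma)A\in R''_r\},
\end{equation}
under which the pairing $L\otimes L^{-1}\to\cO$ is multiplication in $R$.
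\end{prop}
\begin{proof}
Let $\iota:U\to X$ be the inclusion, and let $c\in H^2(X,\iota_!\Z)=H^2_c(U,\Z)$ be Poincar\'e dual to $\gamma$. Sections of $\iota_!\Z$ vanish near $C$, so $\iota_!\Z\subset\cO(-NC)$. Let $c_N$ be the image of $c$ in $H^2(X,\cO(-NC))$.

Represent $c$ by a closed form $\phi$ with compact support in $U$. Then $c_N$ is represented by the $(0,2)$-part of $\phi$, and so
\[
\langle c_N,\psi\rangle=\pm\int_X\phi\wedge\psi=\pm\int_\gamma\psi.
\]
By Lemma \ref{res-lem} and Serre duality,
\begin{equation}\label{key}
\partial[\eta_\gamma]=\pm\tpi\,c_N.
\end{equation}
The same computation with $N=0$ shows that $c$ maps to zero in $H^2(X,\cO)$.

On a sufficiently fine open covering of $X$, we can therefore represent $\tpi\,c$ by a cocycle with values in $\tpi\,\iota_!\Z$ which is the coboundary of a $1$-cochain $h$ with values in $\cO$. Then $\exp(h)$ is a cocycle, and it defines a line bundle $L$ with $c_1(L)=\pm\gamma$.

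The coboundary of $h$ vanishes near $C$. So $h$ restricts to a cocycle on $C_N$, and $L|_{C_N}$ is the exponential of its class $[h]$. By the definition of the connecting map, $\partial[h]=\tpi\,c_N$. Now \eqref{key} and the injectivity of $\partial$ give $[h]=\pm[\eta_\gamma]$. After replacing $L$ by $L^{-1}$ if necessary, a section of $L(r)$ on $C_N$ is a pair $(A,B)\in R'_r\times R''_r$ with $B=\exp(\eta_\gamma)A$. For $L^{-1}$ we use the dual trivializations.
\end{proof}

\subsection{Extension of sections}
\begin{lem}\label{van-lem}
Let $L$ be a line bundle with $L\cdot H=0$. Suppose that
\[
r>d+\sqrt{(d+1)|L^2|},\qquad N>2r.
\]
Then $L(r)$ is globally generated, and $H^0(X,L(r))\to H^0(C_N,L(r))$ is bijective.
\end{lem}
\begin{proof}
Put $a=r-d$. We first show that $aH\pm L$ is ample. Let $E$ be an irreducible curve, and put $t=E\cdot H\geq1$ and $E_0=E-(t/n)H$. By adjunction,
\[
-E_0^2=t^2/n-E^2\leq t^2+2+(d-3-e)t\leq(d+1)t^2.
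\]
Both $L$ and $E_0$ are orthogonal to $H$, so the Hodge index theorem gives
\[
|L\cdot E|=|L\cdot E_0|\leq t\sqrt{(d+1)|L^2|}<at.
\]
Also $(aH\pm L)^2=a^2n-|L^2|>0$. Ampleness follows from Nakai's criterion.

Since $r-2\geq a+(d-3-e)$, Kodaira vanishing gives $H^1(L(r-1))=H^2(L(r-2))=0$. So $L(r)$ is $0$-regular with respect to the ample and globally generated bundle $\cO(1)$. It is therefore globally generated (\cite[Theorem 1.8.5]{La}).

The kernel of the restriction to $C_N$ is the sheaf $L(r-eN)$. Its inverse is ample because $eN-r\geq a$. Its $H^0$ and $H^1$ vanish, again by Kodaira's theorem.
\end{proof}

\subsection{Explicit equations}
\begin{thm}\label{main-thm}
Let $\gamma\in H_2(U,\Z)$ be a Hodge cycle. Take integers
\[
r>d+\sqrt{(d+1)|\gamma\cdot\gamma|},\qquad N>2r,
\]
and define $V^\pm_r$ by \eqref{eta} and \eqref{V}.
\begin{enumerate}
\item The spaces $V_r^\pm$ are nonzero and finite-dimensional. For $A\in V^+_r$ and $A'\in V_r^-$, the product $AA'$ lies in $S_{2r}$.
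\item For every nonzero $A\in V^+_r$, the polynomials $AA'$ $(A'\in V_r^-)$ generate the ideal sheaf of an effective divisor of class $rH\pm\gamma$.
\item If $\gamma$ is strict, the elements of $V_r^\pm$ are Laurent polynomials in which $x$ has exponents $\geq-(d+e)N$. Each of $V_r^\pm$ is then the kernel of a finite matrix, whose entries are polynomials over $\Q$ in the moments of $\gamma$ and the coefficients of $F$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $L$ be as in Proposition \ref{log-prop}. By Lemma \ref{van-lem}, the bundles $L^{\pm1}(r)$ are globally generated and $V_r^\pm\cong H^0(X,L^{\pm1}(r))$. The product
\[
AA'=\big(\exp(\eta_\gamma)A\big)\big(\exp(-\eta_\gamma)A'\big)
\]
lies in $R'_{2r}\cap R''_{2r}$. This space is $S_{2r}$, by \eqref{cap} and $N>2r$. This proves (1).

Let $v,v'$ be the sections on $X$ corresponding to $A,A'$. The elements $vv'$ and $AA'$ of $S_{2r}$ agree modulo $w^N$, so they are equal. The sections $v'$ have no common zero. Hence the products $vv'$ generate the ideal sheaf of the divisor of $v$, which proves (2).

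If $\gamma$ is strict, then $w$ divides $\eta_\gamma$, and $\exp(\pm\eta_\gamma)=\sum_{\nu<N}(\pm\eta_\gamma)^\nu/\nu!$. In each term of $\eta_\gamma$ we have $i\leq d+el\leq(d+e)l$. So $x$ has exponents $\geq-(d+e)N$ in $\exp(\pm\eta_\gamma)$. The same bound holds for $A\in V_r^\pm$, since $A\in\exp(\mp\eta_\gamma)R''$.

Only finitely many monomials of $R'_r$ satisfy this bound. They index the columns of the required matrix. The column of a monomial $M$ lists the coefficients of those terms of $\exp(\pm\eta_\gamma)M$ which contain a negative power of $x$.
\end{proof}

By Lemma \ref{strict-lem}, parts (1) and (2) apply to every primitive integral Hodge class of a smooth surface in $\bP^3$. Part (3) gives generators of $\NS(X)\otimes\Q$ for every cyclic cover of the plane with smooth branch curve. These curves can be chosen over the field generated by the coefficients of $F$ and the moments.

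\section{Examples of Explicit Curves}\label{ex-sect}
We now prove Theorem \ref{fermat-thm}, with the notation of \S\ref{fermat-sect}.

\medskip

\noindent{\bf Step 1} (The cycle). For $\alpha\in\mathfrak B_m$, put
\[
P=\sum_{g\in G}P_g\,g,\qquad P_g=\sum_{\beta\in[\alpha]}\chi_\beta(g),\qquad\gamma_\alpha=P\delta.
\]
Each $P_g$ is a Galois invariant algebraic integer, so $\gamma_\alpha\in H_2(U,\Z)$. The orbit $[\alpha]$ is stable under $\beta\mapsto-\beta$. Hence $P_g=P_{g^{-1}}$, and $m^{-3}P$ is the projector onto the sum of the $\chi_\beta$-eigenspaces with $\beta\in[\alpha]$.

The group $H_2(U,\Q)$ surjects onto the primitive cohomology. By {\bf(a)} and {\bf(b)}, the classes $H$ and $g\gamma_\alpha$ $(g\in G,\ \alpha\in\mathfrak B_m)$ therefore span $\NS(X_m)\otimes\Q$.

\medskip

\noindent{\bf Step 2} (The moments). We have $\mu_{ijk}(\gamma_\alpha)=m^3\mu_{ijk}(\delta)$ if $(i,j,k)\equiv-(\beta_1,\beta_2,\beta_3)$ modulo $m$ for some $\beta\in[\alpha]$. All other moments vanish. Since $\sum_\nu\beta_\nu=2m$, the triples which contribute are
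\[
i=m-\beta_1+mp,\quad j=m-\beta_2+mp',\quad k=m-\beta_3,\quad l=\beta_4+m(p+p')
\]
with $p,p'\geq0$. They all have $l>0$, so $\gamma_\alpha$ is a strict Hodge cycle. From \eqref{pham} and the identity $1/\Gamma(b-p)=(-1)^p(1-b)_p/\Gamma(b)$ we get
\[
\mu_{ijk}(\gamma_\alpha)=(-1)^{p+p'}c_\beta\,\frac{(1-\beta_1/m)_p\,(1-\beta_2/m)_{p'}}{(1+\beta_4/m)_{p+p'}}.
\]
Here $\Phi_k=z^{m-k}$. So the moment series \eqref{eta} of $\gamma_\alpha$ is the series $\eta_\alpha$ of \eqref{eta-alpha}, taken modulo $w^N$.

\medskip

\noindent{\bf Step 3} (The degree). The operator $P$ is self-adjoint, $P^2=m^3P$ and $|P_g|\leq m$. By {\bf(a)},
\[
|\gamma_\alpha\cdot\gamma_\alpha|=m^3\Big|\sum_gP_g\,(\delta\cdot g\delta)\Big|\leq16m^4.
\]
As $m+1<m^2$, Theorem \ref{main-thm} applies with $r=4m^3+m$ and $N=2r+1$. Its matrices have algebraic entries, so their kernels are defined over $\ol\Q$. This proves parts (1) and (2) of Theorem \ref{fermat-thm}. The curve $D_\alpha$ has class $rH\pm\gamma_\alpha$, and part (3) follows from Step 1. \qed

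\bigskip
\begin{center}{\bf Other Examples}\end{center}

\begin{exmp}
The quadric $F=z^2-xy-w^2$ gives a check of the normalization. Let $\gamma$ be the sphere $\{w=1,\ y=-\ol x,\ -1\leq z\leq1\}$. For a suitable orientation, its nonzero moments are $\mu_{ii1}=\int_{-1}^1(t^2-1)^{i-1}dt$. Therefore
\[
\eta_\gamma=\int_{-1}^1\frac{zw\,dt}{xy+(1-t^2)w^2}=\log\frac{z+w}{z-w}.
\]
Already in degree $1$, the space $V_1^\pm$ contains $x$, $z\mp w$ and $(z\mp w)^2/x$. Taking $A=x$, we obtain the ideal $(x,z+w)^2$. It defines twice a line, whose class is indeed $H\pm\gamma$.
\end{exmp}

\begin{exmp}
For $m=12$, the orbit
\[
[\alpha]=\{(1,4,9,10),\ (5,8,9,2),\ (7,4,3,10),\ (11,8,3,2)\}
\]
is exceptional. The reflection and multiplication formulas for $\Gamma$ show that the first of the four terms of $\eta_\alpha$ is
\[
-\frac65\cdot\frac{2^{5/12}\,3^{1/8}}{\sqrt{1+\sqrt3}}\cdot\frac{z^9w^{10}}{x^{11}y^8}\,
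\mathscr F\left(\frac{11}{12},\frac23;\frac{11}6;-\frac{w^{12}}{x^{12}},-\frac{w^{12}}{y^{12}}\right).
\]
\end{exmp}

\begin{exmp}\label{gauss-ex}
The fibrations of Gauss type in \cite{AY} are smooth projective models $Y$ of the irreducible surfaces
\[
Y^\circ:\ v^n=s^a(1-s)^b(1-t^ps)^{n-b},\qquad st(1-s)(1-t^ps)\neq0,
\]
where $0<a,b<n$ are prime to $n$ and $p\geq1$. Put $m=np$ and
\[
s=-\Big(\frac xy\Big)^m,\qquad t=\Big(\frac{yz}{xw}\Big)^n,\qquad
v=\Big(\frac{\epsilon x}y\Big)^{pa}\Big(\frac{\epsilon w}y\Big)^{pb}\Big(1+\frac{z^m}{w^m}\Big).
\]
This maps the open set $\{xyzw(x^m+y^m)\neq0\}$ of $X_m$ to $Y^\circ$. Both surfaces are finite over $(\bP^1\setminus\{0,1,\infty\})^2$ through $(s,t^ps)$. So the map is finite and surjective, and push-forward is surjective on divisor classes with rational coefficients. Hence, for $Y\supset Y^\circ$, the space $\NS(Y)\otimes\Q$ is generated by the images of the curves $gD_\alpha$ and the components of $Y\setminus Y^\circ$.
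\end{exmp}

\section{Converse of Log Formula}\label{conv-sect}
Let $M$ be a finite direct sum of relative homology groups $H_\nu(Y,Z;\Q)$ of pairs of varieties over $\ol\Q$. Let $\Pi$ be its period matrix, with respect to a basis of $M$ and a $\ol\Q$-basis of de Rham cohomology. Deligne's bigrading $M_\C=\bigoplus I^{p,p'}$ defines an action of $(\C^\times)^2$. The Mumford--Tate group $\mathbf G$ is the smallest algebraic $\Q$-subgroup of $\mathrm{GL}(M)$ whose complex points contain the image of this torus.

\medskip

\noindent{\bf Hypothesis (P).} {\it For every such $M$, each polynomial over $\ol\Q$ which vanishes at $\Pi$ also vanishes at $g\Pi$ for all $g\in\mathbf G(\C)$.}

\medskip

This follows from Grothendieck's period conjecture (see \cite{HM}), since $\mathbf G$ lies in the identity component of the motivic Galois group. We now prove Theorem \ref{conv-thm}.

\medskip

\noindent{\bf Step 1} (Contiguity). The number \eqref{value} equals $qJ(a,b,q)$, where
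\[
J(a,b,q)=\sum_{n\geq0}\frac{t_n}{n+q},\qquad t_n=\frac{\Gamma(a+n)\Gamma(b+n)}{\Gamma(a+b+n)\,n!}.
\]
We take this as its definition if $a+b\in\Z_{\leq0}$; the identities below extend to that case by continuity. The sequences $n(n+a+b-1)t_n/(n+q)$ and $nt_n$ both start at $0$ and tend to $1$. Summing their successive differences gives
\[
(q+1-a)(q+1-b)J(a,b,q+1)=q(q+1-a-b)J(a,b,q)+1
\]
and $\sum_nt_n/(n+a+b)=1/(ab)$. By partial fractions, the latter identity gives
\[
(a+b-q)J(a+1,b,q)=(a-q)J(a,b,q)+1/a.
\]
All coefficients are nonzero rational numbers, and $J$ is symmetric in $a$ and $b$. So we may shift $a,b,q$ by integers and assume that
\[
(a-q,\ b-q,\ q)=(i/m,\ j/m,\ k/m),\qquad 0<i,j,k<m,
\]
where $m$ is the least common denominator.

\medskip

\noindent{\bf Step 2} (A relative period, as in \cite{AOT,Te}). By Euler's integral,
\[
J(a,b,q)=\iint_{0<u<s<1}u^{q-1}s^{a-q-1}(1-s)^{b-1}(1-u)^{-b}\,du\,ds.
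\]
The substitution $t=(1-s)/(1-u)$ turns this into
\[
J_{ijk}:=\iint_{s,t\leq1\leq s+t}s^{i/m-1}\,t^{j/m-1}\,(s+t-1)^{k/m-1}\,ds\,dt.
\]
Lift this triangle to the chain $\sigma=\{(s^{1/m}:t^{1/m}:\epsilon(s+t-1)^{1/m}:\epsilon)\}$ in $U\subset X_m$. Its boundary lies in the curve $Z\subset U$ defined by $z(x^m+w^m)(y^m+w^m)=0$. For every triple $(i',j',k')$ we have
\begin{equation}\label{positive}
\int_\sigma\omega_{i'j'k'}=\epsilon^{-i'-j'}m^{-3}J_{i'j'k'}\neq0,
\end{equation}
because the integrand of $J_{i'j'k'}$ is positive.

Let $\chi$ be the character of $G$ on $\omega_{ijk}$. We denote the $\chi$-component of a homology class by a subscript. The curve $Z$ consists of affine lines and the smooth curve $z=0$. The latter is fixed pointwise by $u_3$, whereas $\chi(u_3)\neq1$. So the $\chi$-part of $H_1(Z,\C)$ lies in a rational direct summand of type $(0,0)$, on which Mumford--Tate groups act trivially.

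\medskip

\noindent{\bf Step 3} (Final step). Suppose that $J_{ijk}$ is algebraic over the field generated by $\ol\Q$ and finitely many logarithms of algebraic numbers. These logarithms are periods of a sum $T$ of groups $H_1(\mathbb G_m,\{1,\xi\})$, and $T$ has only Hodge types $(p,p)$. Apply (P) to $M=H_2(U,Z;\Q)\oplus T$. The group $\mathbf G$ commutes with $G$. By Step 2, fact {\bf(a)} and the exact sequence $H_2(U)\to H_2(U,Z)\to H_1(Z)$,
\begin{equation}\label{line}
g\sigma_\chi-\sigma_\chi\in\C\,\delta_\chi\qquad(g\in\mathbf G(\C)).
\end{equation}

Let $\mathbf N$ be the identity component of the kernel of $\mathbf G\to\mathrm{GL}(T)$. By (P), the function $g\mapsto\int_{g\sigma}\omega_{ijk}$ takes finitely many values on $\mathbf N(\C)$, so it is constant there. Since $\int_\delta\omega_{ijk}\neq0$ by \eqref{pham}, it follows from \eqref{line} that $\mathbf N$ fixes $\sigma_\chi$. Both $\mathbf N$ and $\sigma$ are defined over $\Q$. Hence $\mathbf N$ fixes $\sigma_{\chi^h}$ for every $h\in(\Z/m)^\times$.

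If \eqref{cond} fails for some $h$, its left side equals $1$ or $3$. Replacing $h$ by $-h$ if necessary, we may assume that it equals $1$. The least positive residues $(i',j',k')$ of $(hi,hj,hk)$ then have sum $<m$. So $\omega'=\omega_{i'j'k'}$ is holomorphic on $X_m$. Its class in $H^2(U,Z)$ comes from $F^2H^2(X_m,\ol Z)$, and therefore lies in $F^2\cap W_2=I^{2,0}$.

The one-parameter group which acts on $I^{p,p'}$ by $\lambda^{p-p'}$ is connected and acts trivially on $T$. It is thus contained in $\mathbf N(\C)$ and fixes $\sigma_{\chi^h}$. On the other hand, it multiplies $\omega'$ by $\lambda^2$. Consequently
\[
\int_\sigma\omega'=\int_{\sigma_{\chi^h}}\omega'=0,
\]
which contradicts \eqref{positive}. This proves Theorem \ref{conv-thm}. \qed

\end{document}
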